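\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\T{\mathbb T}
\def\P{\mathbf P}
\def\E{\mathbf E}
\def\q{\mathbf q}
\def\p{\mathfrak p}
\DeclareMathOperator{\hgt}{ht}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Quintic interactions on the circle]
{On quintic interactions of finite mass Schr\"odinger waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a power saving over the square root bound for the quadratic Vinogradov system with one variable fixed, in arbitrary finite sets of integers. As a consequence, the random phase approximation of the quintic nonlinearity holds, without any randomness, for linear Schr\"odinger waves on the circle in the critical space $L^2$.
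\end{abstract}
\subjclass{35Q55, 11D45, 42B37}
\keywords{dispersive equations, resonances, discrete restriction.}
\maketitle

\section{Introduction}
Since the work of Bourgain \cite{Bo}, estimates for periodic dispersive equations have rested on counting resonant frequencies. Above the critical regularity a small power of the largest frequency can be lost, and the divisor bound often suffices. At the critical regularity no such loss is allowed. One needs bounds which depend on the number of active modes and not on their position.

We consider the interactions generated by the equation
\begin{equation}\label{nls}
iu_t+u_{xx}=\pm|u|^4u,\qquad x\in\T .
\end{equation}
It conserves the mass $M(u)=\sum_k|\widehat u(k)|^2$, and $L^2$ is its critical space. It is locally well-posed in $H^s$ for $s>0$ \cite{Bo}, and globally in the defocusing case \cite{XYZ}. In $L^2$ the flow map cannot be of class $C^5$ \cite{Ki}, and well-posedness is open.

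A basic question at this regularity is how high modes act on a fixed mode. For the cubic equation they only shift its phase, at a rate given by their mass (see \cite{Mo,OS}). For \eqref{nls}, modes $k_1,\dots,k_5$ force the mode $k=k_1-k_2+k_3-k_4+k_5$ with the detuning
$$
\Omega=k_1^2-k_2^2+k_3^2-k_4^2+k_5^2-k^2 .
$$
Let $\Gamma(k)$ be the set of such quintuples which are \emph{unpaired}, meaning that $\{k_1,k_3,k_5\}\cap\{k_2,k_4,k\}=\emptyset$. The resonance $(N,3N,N,3N,4N)\in\Gamma(0)$ shows that a few remote modes can force the zero mode. Can a cloud of many small modes, of bounded total mass, do the same?

For $n$ modes of amplitude $n^{-1/2}$ this requires $n^{5/2}$ unpaired interactions with bounded $\Omega$. If the frequencies are at most $n^C$, the divisor bound allows only $n^{2+\varepsilon}$. For arbitrary frequencies one has the $L^6$ estimate which was asked for in \cite{BD} and is now known with the sharp logarithmic loss (see \cite{XYZ}, and \cite{DFGGL} for a weak type bound). With H\"older's inequality it gives $n^{5/2+\varepsilon}$, exactly the borderline exponent. We know of no earlier improvement of this exponent. We show that it can be lowered, so that the answer to the question is negative.

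\begin{theorem}\label{th1}
There exist $r>2$ and $C>0$ such that for all sequences $a^1,\dots,a^5$ on $\Z$,
$$
\sup_{k\in\Z}\ \sum_{\Gamma(k)}\frac{|a^1_{k_1}a^2_{k_2}a^3_{k_3}a^4_{k_4}a^5_{k_5}|}{1+|\Omega|}\le C\prod_{i=1}^5\|a^i\|_{\ell^r}.
$$
In particular, any set of $n$ integers contains $O(n^{5/r})$ quintuples of $\Gamma(k)$ with $\Omega=0$.
\end{theorem}

Thus each Fourier coefficient of the unpaired part of the first Picard iterate is controlled by a supercritical norm. This identifies the weak limits of the nonlinearity.

\begin{theorem}\label{th2}
Let $u_j$ and $u$ be $L^2$ solutions of $iu_t+u_{xx}=0$ on $\T$ such that
$$
\|\widehat{u_j}(0)-\widehat u(0)\|_{\ell^\infty}\to0,\qquad M(u_j)\to M(u)+m<\infty .
$$
Then, in the sense of distributions in $(t,x)$,
$$
|u_j|^4u_j\longrightarrow |u|^4u+6m|u|^2u+6m^2u .
$$
Here the products are defined by their space-time Fourier coefficients, which are absolutely convergent sums.
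\end{theorem}

The limit is the mean of $|u+g|^4(u+g)$ for a complex Gaussian $g$ of variance $m$. Both theorems concern linear waves. They do not settle the well-posedness of \eqref{nls} in $L^2$; see Remark~\ref{last}.

Several of our tools come from earlier work. Section~\ref{s3} uses the high--low idea of Guth, Maldague and Wang \cite{GMW} to prove a periodic estimate in the spirit of \cite{FLLS}. Counting congruent pairs with weights $\log p$ is the principle of Gallagher's larger sieve \cite{Ga}; related arguments for squares appear in \cite{CC,De}. We use the Szemer\'edi--Trotter theorem \cite{ST} in the manner of Beck \cite{Be}. Two degenerate cases are treated with the results of \cite{PS,RSZ} and the proximity idea of \cite{SZ}.

\section{Outline of the proof of Theorem~\ref{th1}}
After subtracting $k$ from all frequencies, we are led to the set $V_\tau$ of integer solutions $s=(s_1,\dots,s_5)=(x_1,x_2,x_3,y_1,y_2)$ of
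\begin{equation}\label{sys}
x_1+x_2+x_3=y_1+y_2,\qquad x_1^2+x_2^2+x_3^2+2\tau=y_1^2+y_2^2,
\end{equation}
with $x_i\notin\{0,y_1,y_2\}$ for all $i$. Given the first equation, the second one reads
\begin{equation}\label{fact}
(x_3-y_1)(x_3-y_2)=x_1x_2-\tau .
\end{equation}

\begin{proposition}\label{count}
There exist $\delta>0$ and $C>0$ such that for all nonempty finite sets $A_1,\dots,A_5\subset\Z$, with $n=\max|A_i|$, and all $|\tau|\le n^\delta$,
$$
|V_\tau\cap(A_1\times\dots\times A_5)|\le Cn^{-\delta}\prod_{i=1}^5|A_i|^{1/2}.
$$
\end{proposition}

The proof is by contradiction and has three parts.
\begin{enumerate}
\item We prove an $L^3$ estimate which bounds the number of solutions whose variables are congruent in pairs. It also shows that in a counterexample any two variables are almost independent.
\item For $\tau\ne0$ we fix $(x_1,x_2)$, so that $x_3-y_1$ runs over many divisors of $x_1x_2-\tau$. A sieve argument shows that the ratios of these divisors have small height. This produces many rich lines in a space of bounded dimension, and incidence geometry gives a contradiction.
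\item For $\tau=0$ we have $x_i=a_ib_i$ with $\sum a_i=\sum b_i=0$. We show that the prime factors of $a_i$ and $b_i$ are essentially independent of the solution. The system then becomes linear and has too few solutions.
\end{enumerate}

The following example explains the second part. Replace $\Z$ by $\mathbb F_q[T]$ and let each $A_i$ consist of the $n=q^2$ polynomials of degree at most one. Then \eqref{sys} imposes five equations on ten coefficients, which suggests $q^5=n^{5/2}$ solutions. The divisors of $x_1x_2-\tau$ fill lines in the finite plane $A_i$. We show that an integer counterexample would have a similar geometry, with the rationals of small height in place of $\mathbb F_q$. Real space contains no such configuration.

\section{A density estimate}\label{s3}
Let $e_k=e^{i(kx-k^2t)}$ and $f_A=\sum_{k\in A}e_k$. Norms refer to the normalized measure on $\T^2$.

\begin{lemma}\label{dens}
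Let $n\ge2$, and let a set of at most $2n$ integers be partitioned into classes $I$. Let $f_I=\sum_{k\in I}a_ke_k$ with $1/n\le|a_k|\le n$, and $m_I=\|f_I\|_2^2$. Then
$$
\Big\|\sum_I(|f_I|^2-m_I)\Big\|_3\le C(\log n)^C\Big(\sum_Im_I^{3/2}\Big)^{2/3}.
$$
\end{lemma}

\begin{proof}
Let $\mathcal A<\infty$ be the best constant for the given $n$.

\emph{Separated frequencies.} Let $F=(f_I)$ and $G=(g_I)$ be two such families with $L$ members each. Assume that their frequencies lie in an interval of length $4N$, and that those of $F$ are at distance at least $N$ from those of $G$. Multiply $F$ and $G$ by constants so that each has total mass one, and assume that all members then have mass $\sim1/L$. We claim that for integers $K\ge1$
\begin{equation}\label{weak}
\operatorname{mes}\{\min(|F|^2,|G|^2)>C_0K\}\lesssim K^{-3}L^{-1}.
\end{equation}
Cut each member into at most $2K+1$ blocks $f_\theta$ of consecutive frequencies. We do this so that each block is a single frequency or carries at most $1/K$ of the mass of the member. Let $S=\sum|f_\theta|^2$, summed over the blocks of both families. Since $e_k\overline{e_l}$ determines $(k,l)$ for $k\ne l$,
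\begin{equation}\label{var}
\|S-2\|_2^2\lesssim (KL)^{-1}.
\end{equation}
By a Galilean transformation and a dilation we regard all functions as periodic functions on $\R^2$, with frequencies in $[0,4]$ and $N=1$.

At a point of the set in \eqref{weak} we have $S>3$. Let $B$ be the largest disc centered there on which the mean of $S$ is at least $3$, and let $\varrho$ be its radius. Take a Schwartz function $\phi$ adapted to $B$, with $|\phi|\ge1$ on $5B$ and spectrum in the disc of radius $1/\varrho$. By maximality, $\int|\phi|^2S\lesssim \varrho^2$.

Write $F=F'+F''$, where $F'$ contains the blocks whose frequencies span a length at most $1/\varrho$. For these blocks Bernstein's inequality gives $\sup|\phi f_\theta|^2\lesssim \varrho^{-2}\int|\phi f_\theta|^2$. Hence $|F'|^2\lesssim K$ on $5B$. For the other blocks of a given member, the spectra of $\phi f_\theta$ have bounded overlap, so $\int|\phi F''|^2\lesssim \varrho^2$. The same holds for $G$. The two pieces of the parabola are transversal, and therefore
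$$
\int|\phi F''|^2|\phi G''|^2\lesssim \varrho^{-2}\int|\phi F''|^2\int|\phi G''|^2\lesssim \varrho^2 .
$$
If $C_0$ is large, the set in \eqref{weak} thus meets $5B$ in measure $\lesssim K^{-2}|B|\le K^{-2}\int_B(S-2)^2$. Vitali's covering lemma and \eqref{var} prove \eqref{weak}.

Since $|F|^2\le2n$, it follows that $\|(\min(|F|^2,|G|^2)-C_0)_+\|_3^3\lesssim L^{-1}\log n$. Let $D=\sum f_I\overline{g_I}$. Then $\|D\|_2^2\lesssim1/L$ and, for $0<\eta<1$,
$$
|D|\le\eta\max(|F|^2,|G|^2)+\eta^{-1}\min(|F|^2,|G|^2).
$$
We use the $L^2$ bound where $|D|\le C/\eta$ and this inequality elsewhere. By the definition of $\mathcal A$ we get $\|D\|_3\lesssim\mathcal BL^{-1/3}$, where $\mathcal B=\eta\mathcal A+\eta^{-1}\log n$. Grouping the members by the dyadic sizes of their masses, we obtain for all separated families
\begin{equation}\label{sep}
\Big\|\sum_If_I\overline{g_I}\Big\|_3\lesssim\mathcal B(\log n)^2\Big(\sum_I(\|f_I\|_2\|g_I\|_2)^{3/2}\Big)^{2/3}.
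\end{equation}

\emph{Summation.} Bisect the ordered set of all frequencies repeatedly. There are $O(\log n)$ generations of pieces $J=J^-\cup J^+$. Choose a half-integer $c_J$ between $J^-$ and $J^+$. The function to be estimated is the sum over all $J$ of $2\operatorname{Re}D_J$, where $D_J=\sum_If_{I\cap J^+}\overline{f_{I\cap J^-}}$. Write $D_J=\sum_lD_{J,l}$, where $D_{J,l}$ contains the pairs whose larger distance to $c_J$ lies in $[2^l,2^{l+1})$. Each $D_{J,l}$ is a sum of two terms covered by \eqref{sep}, and its spectrum lies in
$$
2^l\le\xi\le2^{l+2},\qquad|\sigma+2c_J\xi|\le4^{l+1}.
$$
Fix a generation and $l$. The pieces with $D_{J,l}\ne0$ span disjoint intervals of length at least $2^l$. So these parallelograms admit smooth cutoffs with bounded overlap and with kernels bounded in $L^1$. Interpolation between $L^2$ and $L^\infty$ gives $\|\sum_JD_{J,l}\|_3^{3/2}\lesssim\sum_J\|D_{J,l}\|_3^{3/2}$. We sum over $l$ in $\ell^2$ by the Littlewood--Paley inequality in $x$, and apply \eqref{sep} and Minkowski's inequality. The generation contributes at most
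$$
C\mathcal B(\log n)^2\Big(\sum_{J,I}(m_{I\cap J^+}m_{I\cap J^-})^{3/4}\Big)^{2/3}\le C\mathcal B(\log n)^2\Big(\sum_Im_I^{3/2}\Big)^{2/3}.
$$
Thus $\mathcal A\lesssim(\log n)^3(\eta\mathcal A+\eta^{-1}\log n)$. We conclude by taking $\eta=c(\log n)^{-3}$.
\end{proof}

Given an equivalence relation and two sets $A,B$ of at most $n$ elements, let $\mathcal N(A,B)$ be the number of pairs $(a,b)\in A\times B$ with $a\sim b$ and $a\ne b$. Let $D_{A,B}$ be the sum of $e_a\overline{e_b}$ over these pairs. Then $\|D_{A,B}\|_2^2=\mathcal N(A,B)$. If $A=B$ or $A\cap B=\emptyset$, we have, up to factors $C(\log n)^C$,
\begin{equation}\label{D}
\|f_A\|_6\le|A|^{1/2},\qquad\|D_{A,B}\|_3^3\le(|A||B|)^{1/2}\mathcal N(A,B).
\end{equation}
The first bound is Lemma~\ref{dens} with one class. For $A=B$ the second follows from the lemma and the Cauchy--Schwarz inequality, after removing the singletons. For disjoint sets we apply the lemma to $t_If_{A\cap I}+i^\nu t_I^{-1}f_{B\cap I}$, with $t_I^4=|B\cap I|/|A\cap I|$, and polarize. By dilation, \eqref{D} also holds for rational frequencies.

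\section{Extremal families of solutions}
Assume that Proposition~\ref{count} is false. Then there is a sequence of examples with $n\to\infty$, $|\tau|\le n^{o(1)}$, and sets $\Sigma\subset V_\tau\cap\prod A_i$ such that
$$
|\Sigma|\gtrapprox\Pi:=\prod|A_i|^{1/2}.
$$
Here $X\lessapprox Y$ means $X\le n^{o(1)}Y$, and $X\approx Y$ means that both inequalities hold. All objects depend on the index of the sequence, and error terms are uniform in $s\in\Sigma$. We also write $X_1,X_2,X_3,Y_1,Y_2$ for $A_1,\dots,A_5$.

A subset of $\Sigma$, defined along a subsequence, is \emph{large} if it has $\gtrapprox\Pi$ elements. To \emph{refine} is to replace $\Sigma$ by a large subset. We shall refine finitely many times. Coloring the integers at random with two colors, we may assume that every $X_i$ is disjoint from every $Y_j$.

A \emph{fiber} is a nonempty set of all solutions in $\Sigma$ with given $(x_1,x_2)$. After each refinement we repeatedly delete the values of $s_i$ taken less than $|\Sigma|/(20|A_i|)$ times, and the fibers with less than $|\Sigma|/(20|X_1||X_2|)$ elements. Here $|\Sigma|$ is the size before deletion, so most solutions survive. Therefore \emph{the solutions having $s_i$ among any $\gtrapprox|A_i|$ of its values form a large set}.

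\begin{lemma}\label{pair}
Let $i\ne j$.
\begin{enumerate}
\item[(a)] For $G\subset A_i\times A_j$, the number of $s\in\Sigma$ with $(s_i,s_j)\in G$ is
$$\lessapprox\Pi\,\big(|G|/(|A_i||A_j|)\big)^{1/2}.$$
In particular $(s_i,s_j)$ takes $\approx|A_i||A_j|$ values on $\Sigma$.
\item[(b)] There is $a\in A_j$ such that the solutions $s$ for which $(s_i,a)$ is one of these values form a large set.
\item[(c)] If $\phi(s_i)=\psi(s_j)$ on $\Sigma$, we can refine so that $\phi(s_i)$ is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
The number in (a) is at most a Fourier coefficient of a product of four exponential sums. The sum over $G$ has $L^2$ norm at most $(2|G|)^{1/2}$, and we bound the other three in $L^6$ by \eqref{D}. For (b) take $a$ with the most neighbors. Assertion (c) follows from (b).
\end{proof}

We write $\hgt(a/b)=\log\max(|a|,|b|)$ for a fraction in lowest terms. This height is subadditive under products and quotients, and under sums up to $\log2$. Passing to a subsequence, we have $\tau\ne0$ always or $\tau=0$ always.

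\section{The nonresonant case}
Let $\tau\ne0$. We may assume $|X_i|\approx n^{\xi_i}$ and $|Y_j|\approx n^{\eta_j}$, with $\xi_1\le\xi_2\le\xi_3$ and $\eta_2\le\eta_1$. Let $H$ be half the sum of these five exponents. By Lemma~\ref{pair}(a), the sum of any two of them is at most $H$. Set
$$
\rho=H-\xi_1-\xi_2\ge0,\qquad\rho'=H-\xi_2-\eta_2\ge0 .
$$

\begin{lemma}
We have $\rho>0$ and $\rho'>0$.
\end{lemma}
\begin{proof}
Suppose that $\rho'=0$. Since $2\rho'=\xi_1+(\xi_3-\xi_2)+(\eta_1-\eta_2)$, the bound on sums of two exponents gives $\xi_1=0$ and shows that the other four equal $1$. Fix a value of $x_1$ carrying $\gtrapprox n^2$ solutions and put $w=x_1-y_1$. These solutions lie on the irreducible surface
$$
(x_2+w)(x_3+w)=wx_1+\tau .
$$
By \cite{RSZ}, an irreducible surface of bounded degree whose equation involves all three variables contains $O(n^{11/6})$ points of an $n\times n\times n$ grid, unless near a generic point it has the form $\phi_1(x_2)+\phi_2(w)+\phi_3(x_3)=0$ with invertible analytic $\phi_i$. In that case
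$$
\frac{\partial x_3/\partial w}{\partial x_3/\partial x_2}=\frac{(x_2+w)^2-x_1x_2+\tau}{wx_1+\tau}
$$
would be a function of $x_2$ times a function of $w$. It is not, so $\rho'>0$.

Suppose that $\rho=0$. Then $\xi_1=\xi_2=\xi_3=\eta_1+\eta_2=1$ and $\eta_1\ge1/2$. Fix a value $y$ of $y_2$ carrying $\gtrapprox n|Y_1|$ solutions. They satisfy
$$
y_1=g(x_1,x_2),\qquad g(a,b)=g(b,a)=b+\frac{P(a)}{a+b-y},\quad P(a)=a^2-ay+\tau,
$$
and $P(x_1)P(x_2)\ne0$. For given $y_1$ the points $(x_1,x_2)$ lie on an ellipse, so there are at most $2n$ of them. Hence for $\gtrapprox n^{1/2}$ values of $y_1$ there are $\gtrapprox n$ points on a monotone arc. For half of the consecutive points $(a,b)$, $(a',b')$ on the arc, the ranks of $a,a'$ in $X_1$ and of $b,b'$ in $X_2$ differ by $n^{o(1)}$. We obtain $\gtrapprox n^{3/2}$ incidences between $\lessapprox n$ points $(b,b')$ and $\lessapprox n$ cubic curves $g(a,\cdot)=g(a',\cdot)$, with $a\ne a'$ and $b\ne b'$.

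The map $g(a,\cdot)$ has degree two and critical values $y-a\pm2\sqrt{P(a)}$, which determine $a$. So each curve is irreducible. Its asymptotes $b=y-a$ and $b'=y-a'$ determine $(a,a')$. Thus two curves meet in at most nine points and, by the symmetry of $g$, two points lie on at most nine curves. Under these conditions $m$ points and $m$ curves have $O(m^{4/3})$ incidences \cite{PS}. This is a contradiction.
\end{proof}

Let $R=\Pi/(|X_1||X_2|)\approx n^\rho$, so that $\Pi R=|X_3||Y_1||Y_2|$. By Lemma~\ref{pair}(a) we can refine so that all fibers have $\approx R$ elements. Put
$$
e=x_1+x_2,\qquad u=x_3-y_1=y_2-e,\qquad v=x_3-y_2=y_1-e .
$$
By \eqref{fact}, the nonzero integer $\nu=uv=x_1x_2-\tau$ is constant on fibers. Within a fiber each of $x_3,y_1,y_2$ determines the solution up to two choices. So $\rho\le\min(\xi_3,\eta_1,\eta_2)$. This forces $\xi_2>0$, since otherwise $\rho=H$ and $2H\ge3H$.

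\begin{lemma}\label{arch}
We can refine so that $N\le|u|\le2N$ for a fixed $N$, and each of the five variables lies in an interval of length $O(N)$.
\end{lemma}
\begin{proof}
We first note an analogue of Lemma~\ref{pair}(c): if a function $\phi$ of one of $x_3,y_1,y_2$ is constant on fibers, we can refine so that it is constant. Indeed, let $A$ be the set of that variable and $A',A''$ those of the other two. Count the pairs of solutions in a common fiber by \eqref{D}, for the relation defined by $\phi$. This gives
$$
\Pi R\lessapprox\Pi+(|A|\mathcal N(A,A))^{1/3}|A'||A''| .
$$
So $\mathcal N(A,A)\gtrapprox|A|^2$, and one class has $\gtrapprox|A|$ values.

Bisect repeatedly the ordered set of values of $x_3$ and $y_1$. Refine so that $x_3$ and $y_1$ are always separated at the same generation. The last piece containing both is then a function of either one, so we can make it constant. Thus a constant $c$ lies between $x_3$ and $y_1$. In the same way a constant $c'$ lies between $y_2$ and $e$, and
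$$
|u|=|x_3-c|+|y_1-c|=|y_2-c'|+|e-c'| .
$$
Refine so that a fixed term in each of the two sums is at least $|u|/2$, and the ratio of the dyadic sizes of these two terms is fixed. By Lemma~\ref{pair}(c) or its analogue, we can make these sizes constant. This confines $x_3,y_1,y_2$ and $e$. Finally $\lfloor x_1/N\rfloor+\lfloor x_2/N\rfloor$ takes $O(1)$ values, and Lemma~\ref{pair}(c) confines $x_1$ and $x_2$.
\end{proof}

We replace each $A_i$ by the set of values of $s_i$. Let $h=\log(C_1N)$, where $C_1N$ bounds the differences within each $A_i$ and between $X_3$ and $Y_1$. Since $N\gtrapprox R$, we have $h\gtrsim\log n$. Two solutions in a fiber satisfy $|v-v'|=|\nu||u-u'|/|uu'|$, so $|\nu|\lesssim N^3$.

For a $J$-tuple $\q$ of prime powers let $w(\q)=\prod(\Lambda(q_i)/h)$, where $\Lambda$ is the von Mangoldt function. Divisibility and congruence refer to the least common multiple of $\q$. For $d\ne0$,
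\begin{equation}\label{weight}
\sum_{\q|d}w(\q)=\Big(\frac{\log|d|}h\Big)^J .
\end{equation}
For congruence modulo $\q$, let $\kappa_\q$ be the sum of $\mathcal N(A,B)/(|A||B|)$ over $(A,B)=(X_1,X_1)$, $(X_2,X_2)$, $(Y_2,Y_2)$, $(X_3,Y_1)$. Then
\begin{equation}\label{sieve}
\sum_\q w(\q)\kappa_\q\le4 .
\end{equation}
Let $\Sigma_\q$ be any set of solutions with $\q|u$, and $Y_\q$ the set of its values of $y_2$. Put
$$
\mu_\q=|Y_\q|/|Y_2|,\qquad\kappa'_\q=\mathcal N(Y_\q,Y_\q)/|Y_2|^2\le\kappa_\q .
$$
Two distinct elements of $\Sigma_\q$ in a common fiber satisfy $y_2\equiv y_2'$, $x_3\equiv y_1$ and $x_3'\equiv y_1'$. By \eqref{D}, the number $T_\q$ of such pairs obeys
\begin{equation}\label{T}
T_\q\le2\|D_{Y_\q,Y_\q}\|_3\|D_{X_3,Y_1}\|_3^2\lessapprox\Pi R\,(\mu_\q\kappa'_\q)^{1/3}\kappa_\q^{2/3}.
\end{equation}

\begin{lemma}\label{gap}
We can refine so that $\log\gcd(u,u')\ge h-o(h)$ for any two solutions in a common fiber.
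\end{lemma}
\begin{proof}
Fix $\varepsilon>0$ with $\varepsilon\log5<\min(\rho,\rho'/3)$ and let $J=\lfloor\varepsilon\log n\rfloor$. Give each pair $(s,\q)$ with $\q|u$ the weight $w(\q)$. By \eqref{weight} the total weight is $\gtrsim|\Sigma|$. Let $\theta(s,\q)$ be the proportion of the fiber of $s$ on which $\q|u$. Since $\q|\nu$ and $\log|\nu|\le4h$, we have $\sum w/\theta\le4^J|\Sigma|$. The pairs with $\theta<5^{-J}$ are therefore negligible. So there is a dyadic range $\theta\approx n^{-\omega}$, with $0\le\omega\le\varepsilon\log5$, which carries weight $\gtrapprox\Pi$.

Suppose that $\omega>0$. Let $\Sigma_\q$ consist of the solutions with $\theta(s,\q)$ in this range, and let $\zeta_\q$ be the density of its projection in $X_1\times X_2$. Then $\sum w\zeta_\q\gtrapprox n^\omega$. By \eqref{sieve} there is $\q$ with $\zeta_\q>0$ and
\begin{equation}\label{few}
\kappa_\q\lessapprox n^{-\omega}\zeta_\q .
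\end{equation}
On $\Sigma_\q$ we have $x_1x_2\equiv\tau$. This congruence matches each class of one variable with at most $|\tau|$ classes of the other. By the Cauchy--Schwarz inequality, $\zeta_\q\le|\tau|(\kappa_\q+1/|X_1|)$. With \eqref{few} this yields
$$
\zeta_\q\lessapprox1/|X_1|,\qquad\kappa_\q\lessapprox n^{-\omega}/|X_1| .
$$
On the other hand $T_\q\approx\Pi R\,\zeta_\q n^{-2\omega}$, so \eqref{T} and \eqref{few} give $\mu_\q\gtrapprox n^{-3\omega}$. Each element of $Y_\q$ is congruent to $\gtrapprox Rn^{-\omega}$ others. Hence $\kappa_\q\gtrapprox n^{-4\omega}R/|Y_2|$. Since $R|X_1|/|Y_2|\approx n^{\rho'}$, we get $\rho'\le3\omega$, contrary to the choice of $\varepsilon$.

Thus $\omega=0$. By \eqref{weight}, the sum of $(\log\gcd(u,u')/h)^J$ over the pairs in a common fiber is $\gtrapprox\Pi R$. As $J\sim\log n$, we have $\log\gcd(u,u')\ge h-o(h)$ for $\gtrapprox\Pi R$ pairs. In each fiber we choose a solution with the most partners and keep only its partners.
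\end{proof}

Call a rational number \emph{small} if its height is $o(h)$. Within a fiber, $u'/u=v/v'$ is small. The next lemma holds for every further refinement.

\begin{lemma}\label{dir}
{\rm(a)} There is a value $T$ of $u$ such that the solutions with $u/T$ small have $\gtrapprox|Y_2|$ values of $y_2$.

{\rm(b)} There are $\gtrapprox|Y_2|^2$ pairs $(y,y')$ of distinct values of $y_2$ such that $(y-y')/u$ is small for some solution with $y_2=y$.
\end{lemma}
\begin{proof}
Take $J=M\log n$, where $M\to\infty$ so slowly that $(\log\gcd(u,u')/h)^J\approx1$ within fibers. Call $\q$ \emph{faithful} for $s$ if $\q|u$ and every nonzero $d\in(Y_2-Y_2)\cup(X_3-Y_1)$ divisible by $\q$ satisfies $\log\gcd(d,u)\ge(1-3/M)h$. For such $d$ the ratio $d/u$ is small. By \eqref{weight}, the unfaithful $\q|u$ have total weight at most $2n^2(1-3/M)^J\le2/n$.

Let $\Sigma_\q$ be the set of solutions for which $\q$ is faithful. Then $\sum wT_\q\gtrapprox\Pi R$. By \eqref{T}, \eqref{sieve} and H\"older's inequality, $\sum w\mu_\q\kappa'_\q\gtrapprox1$. So $\mu_\q\gtrapprox1$ for some $\q$, which gives (a). Also $\sum w\kappa'_\q\gtrapprox1$. A pair of distinct elements of $Y_2$ is counted in this sum with total weight at most one, which gives (b).
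\end{proof}

We now introduce coordinates. Call $T_1,\dots,T_d$ \emph{independent} if, for some fixed $\eta>0$, they satisfy no nontrivial linear relation with rational coefficients of height at most $\eta h$. Let $W$ denote their linear combinations with small coefficients. We claim that, after refinement, $u\in W$ on $\Sigma$ for some independent family.

We start from $d=0$ and maintain the following property: for each solution, $y_2+W$ contains $\gtrapprox R^d$ elements of $Y_2$. If $u\in W$ on a large set, we refine and stop. Otherwise there is $\eta>0$ such that, for half of the solutions, $u$ has no representation with coefficients of height at most $\eta h$. Refine to those, and let $T_{d+1}$ be given by Lemma~\ref{dir}(a). The new family is independent. Let $y$ be one of the values in that lemma. Its fiber provides $\approx R$ values $y+rT_{d+1}$ of $y_2$, with $r$ small. Their translates of $W$ are disjoint by independence, and each contains $\gtrapprox R^d$ elements of $Y_2$. Restricting $y_2$ to these values $y$, we obtain the property for $d+1$. Since $|Y_2|\le n$, the process stops with $d\le1/\rho$.

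Among the pairs of Lemma~\ref{dir}(b), keep those in which $y$ has at least half the average number of partners. Choose a common partner $y^0$ of $\gtrapprox|Y_2|$ such elements $y$. Then $\gtrapprox|Y_2|^2$ of the pairs lie in $y^0+W$. By independence, the points of $y^0+W$ have unique small coordinates in $\Q^d$. In these coordinates the line through $y$ and $y'$ has the direction of $u$. So it contains the $\approx R$ values of $y_2$ of a fiber.

Project generically to a plane. By the Szemer\'edi--Trotter theorem, the lines containing between $k\ge2$ and $2k$ out of $m$ points cover $O(m^2/k+mk)$ pairs. Summing over dyadic $k\gtrapprox R$, we find a line with $\gtrapprox|Y_2|$ values of $y_2$. Refine so that $y_2$ lies on this line. Then all differences of values of $y_2$ are small multiples of one number $T$.

Within a fiber $u-u'=y_2-y_2'$, and $u'/u\ne1$ is small. Hence $u/T$ is small on $\Sigma$, and $\log|T|=h+o(h)$. By Lemma~\ref{pair}(b) we can refine so that $(y_1-c)/T$ is small for a constant $c$. Since $v-v'=y_1-y_1'$ within a fiber, $v/T$ is small too. Therefore $\nu/T^2$ is small on $\Sigma$.

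As $\xi_2>0$, there are two solutions with the same $x_1$ and with $x_2\ne x_2'$. For them $\log\gcd(\nu,\nu')\ge2h-o(h)$. But this gcd divides
$$
x_2'\nu-x_2\nu'=\tau(x_2-x_2')\ne0,
$$
whose absolute value is at most $e^{h+o(h)}$. This contradiction settles the case $\tau\ne0$.

\section{The resonant case}
Let $\tau=0$. The matrix
$$
\begin{pmatrix}x_1&x_3-y_1&x_2-y_2\\ x_3-y_2&x_2&x_1-y_1\\ x_2-y_1&x_1-y_2&x_3\end{pmatrix}
$$
has nonzero entries, and its rows and columns sum to zero. By \eqref{fact} it has rank one. It is thus of the form $(a_ib_j)$ with $\sum a_i=\sum b_j=0$. The system is invariant under dilations, so we allow rational solutions. Let $h(s)=1+\max_i\hgt(s_i/x_1)$.

\begin{lemma}\label{scale}
After a refinement and a dilation, there is $h\to\infty$ such that $h(s)\sim h$ and $\hgt(s_i)\lesssim h$ on $\Sigma$.
\end{lemma}
\begin{proof}
Consider the pairs $(x_1,x_2)$ for which fewer than $\theta|X_2|$ elements $c\in X_2$ satisfy $\hgt(x_1/c)\le\hgt(x_1/x_2)$. They have density at most $\theta$. By Lemma~\ref{pair}(a) they carry less than half of $\Sigma$ for a suitable $\theta\approx1$. Averaging over $c$, we find $c$ with $\hgt(x_1/c)\le h(s)$ on a large set. After division by $c$ we have $1+\max\hgt(s_i)\sim h(s)$ there.

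By the linear equation, the two largest of the numbers $1+\hgt(s_i)$ are comparable. Lemma~\ref{pair}(c) allows us to fix their dyadic size $h$. If $h$ stayed bounded, so would $|\Sigma|$, whereas $\Pi\ge n^{1/2}$.
\end{proof}

We write $\P$ and $\E$ for the uniform probability on $\Sigma$ and its expectation.

\begin{lemma}\label{stable}
Let $\Phi_i$ be uniformly bounded maps from $A_i$ to real Hilbert spaces. We can refine so that, with $m_i=\E\,\Phi_i(s_i)$:
\begin{enumerate}
\item[(a)] the mean of $\Phi_i(s_i)$ on any large subset is $m_i+o(1)$ in norm;
\item[(b)] for $i\ne j$ and any uniformly bounded operators $U$,
$$\E\langle U\Phi_i(s_i),\Phi_j(s_j)\rangle=\langle Um_i,m_j\rangle+o(1).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi=\bigoplus\Phi_i$, with mean $m$. By a diagonal argument, the supremum of $\limsup\|m\|$ over all refinements is attained as a limit. Take such a refinement, and keep the solutions with $\langle\Phi,m\rangle\ge\|m\|^2-1/\log n$. They have proportion $\gtrsim1/\log n$. The mean $m'$ on any large subset of these satisfies $\langle m',m\rangle\ge\|m\|^2-o(1)$ and $\|m'\|\le\|m\|+o(1)$. This proves (a).

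If (b) fails then, after changing the sign of $U$ if necessary, $\langle U(\Phi_i(s_i)-m_i),\Phi_j(s_j)\rangle\ge\eta>0$ on a large set. By Lemma~\ref{pair}(b), the same holds on a large set with $s_j$ replaced by a constant. This contradicts (a).
\end{proof}

A \emph{place} is a pair $\p=(p,j)$, with $p$ prime and $j\in\Z$. We call it positive if $j\ge1$. We write $\p|d$ if $v_p(d)\ge j$; this defines a congruence relation on $\Q$. Give $\p$ the measure $\lambda(\p)=(\log p)/h$. For $d\ne0$ of height $O(h)$, the positive places dividing $d$ have measure $O(1)$.

We first remove the denominators. Apply Lemma~\ref{stable} in $L^2(\lambda)$ to the indicators of $\{\p:j\le0,\ \p\nmid s_i\}$, with means $\pi_i$. By the linear equation, a place in one of these five sets lies in a second one. On $Z=\{\max\pi_i\le1/10\}$ we therefore have
\begin{equation}\label{twice}
\sum_i\int_Z\pi_i\,d\lambda\le\sum_{i\ne l}\int_Z\pi_i\pi_l\,d\lambda+o(1)\le\frac25\sum_i\int_Z\pi_i\,d\lambda+o(1).
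\end{equation}
So the left side is $o(1)$. The complement of $Z$ has bounded measure and the form $\{-\ell_p<j\le0\}$. We multiply all variables by $\prod p^{\ell_p}$ and refine. Then Lemma~\ref{scale} still holds, and on $\Sigma$
\begin{equation}\label{den}
\sum_p\delta^0_p\log p=o(h),\qquad\delta_p^0=\max_i\,(-v_p(s_i))_+ .
\end{equation}

For a given prime, let $\alpha_i$, $\beta_i$ and $\gamma$ be the least valuations in row $i$, in column $i$ and in the whole matrix. Since the rank is one,
\begin{equation}\label{val}
v_p(x_i)=\alpha_i+\beta_i-\gamma,\qquad-\delta^0_p\le\gamma\le\min(\alpha_i,\beta_i).
\end{equation}
Let $\Phi_i(x_i)=(1_{\p|x_i}-1_{\p|1})_\p\in L^2(\lambda)$ for $i=1,2,3$.

\begin{lemma}\label{rare}
Let $\varepsilon>0$. After refinement there is a set $\mathcal P=\{1\le j\le L_p\}$ of bounded measure such that, for every solution and $i=1,2,3$, the positive places outside $\mathcal P$ which divide $x_i$ have measure at most $\varepsilon$.
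\end{lemma}
\begin{proof}
Apply Lemma~\ref{stable} to the $\Phi_i$. Let $\mathcal P$ be the set of positive places dividing some $x_i$ with probability at least $\eta$. We shall choose $\eta$ small; the constants $C$ below do not depend on it. If the conclusion fails, then on a large set the measure in question exceeds $\varepsilon$, say for $i=3$.

For $\p=(p,j)$ put $\p'=(p,\lceil j/2\rceil)$. If $j\le v_p(x_3)-\delta_p^0$, then by \eqref{val} $\p'$ divides the third row or the third column. By \eqref{den} and symmetry, each $s$ in a large set has a set $Q(s)$ of positive places $\p\notin\mathcal P$, of measure between $\varepsilon/3$ and $C$, such that
\begin{equation}\label{cong}
\p\,|\,x_3,\qquad\p'\,|\,x_2-y_1,\qquad\p'\,|\,x_1-y_2 .
\end{equation}
The mean of $\langle\Phi_3,1_{Q(s)}\rangle$ is at most $C\eta$. By Lemma~\ref{stable}(a) there is $c>0$ such that, for every $s$, it exceeds $2C\eta$ for at most $n^{-c}|X_3|$ values of $x_3$. Otherwise these values would carry a large set. We replace $X_3$ by the set of values of $x_3$.

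Take $J=\lfloor c'\log n\rfloor$, with $c'>0$ so small that $\eta^J\ge n^{-c/2}$. Give the $J$-tuples $\q$ of positive places the product measure. Let $\mu_\q$ be the proportion of $X_3$ divisible by all entries of $\q$. Its integral over $Q(s)^J$ is at most $(C\eta)^J$. Hence
$$
\mu_\q\le\mu^*:=(C\eta/\varepsilon)^J
$$
on at least half of $Q(s)^J$.

Let $\kappa_\q$ and $\widetilde\kappa_\q$ be the proportions of pairs in $X_2\times Y_1$ and in $X_1\times Y_2$ which are congruent modulo $\q'$. We count the solutions satisfying \eqref{cong} for all entries of $\q$ by H\"older's inequality with exponents $6,2,3$ and by \eqref{D}. If $\mu_\q\le\mu^*$, their number is
$$
\lessapprox\Pi\,\mu_\q^{1/2}\kappa_\q^{1/2}\widetilde\kappa_\q^{1/3}\le\Pi\,(\mu^*)^{1/3}(\mu_\q+\kappa_\q+\widetilde\kappa_\q).
$$
All heights are $O(h)$, so the last factor has integral at most $C^J$ over all $\q$. We obtain $(\varepsilon/3)^J\lessapprox C^J(C\eta/\varepsilon)^{J/3}$. This is false for small $\eta$, since $J\sim\log n$.
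\end{proof}

Fix a small $\varepsilon$ and the set $\mathcal P$. For each $\p\in\mathcal P$ take a Hilbert space with an orthonormal basis indexed by the classes modulo $\p$. Let $\Psi_i(s_i)$ be the direct sum over $\mathcal P$ of $\lambda(\p)^{1/2}$ times the basis vector of the class of $s_i$. We apply Lemma~\ref{stable} to the $\Phi_i$ and $\Psi_i$ together. Block diagonal operators in (b) show that, outside a subset of $\mathcal P$ of measure $o(1)$, the matrices
\begin{equation}\label{cov}
\big(\P(s_i\equiv c,\ s_l\equiv c')-\P(s_i\equiv c)\P(s_l\equiv c')\big)_{c,c'},\qquad i\ne l,
\end{equation}
have trace norm $o(1)$.

Call $\p\in\mathcal P$ \emph{frozen} if each of the five variables lies in one class modulo $\p$ with probability at least $9/10$. The frozen places form a set $\mathcal F=\{1\le j\le j^*_p\}$. For each $p$ let $c_i$ represent the dominant class of $s_i$ at the level $j^*=j_p^*$, with $c_i=0$ if $j^*=0$. Let $\delta_p=\delta_p(s)\ge0$ be the least integer such that $v_p(s_i-c_i)\ge j^*-\delta_p$ for all $i$. Then
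\begin{equation}\label{dev}
\E\sum_p\delta_p\log p=o(h).
\end{equation}
Indeed, the dominant classes satisfy the linear equation, so no variable can leave its class alone. By \eqref{cov}, the computation \eqref{twice} applies on $\mathcal F$ to the probabilities of leaving. This bounds the contribution of the positive levels. The other levels are controlled by \eqref{den}, as $-v_p(c_i)\le2\,\E\,\delta_p^0$.

Define $\alpha_i^*,\beta_i^*,\gamma^*$ like $\alpha_i,\beta_i,\gamma$, but from $(c_1,\dots,c_5)$ and truncated above at $j^*$. They do not depend on $s$. They differ from $\min(\alpha_i,j^*)$, $\min(\beta_i,j^*)$, $\min(\gamma,j^*)$ by at most $\delta_p$.

\begin{lemma}\label{frozen}
The places of $\mathcal P\setminus\mathcal F$ which divide a row or a column have expected measure $o(1)$.
\end{lemma}
\begin{proof}
Otherwise, by symmetry, there are $\eta>0$ and a set of measure at least $\eta$ of places $\p=(p,j^*+r)\in\mathcal P$, $r\ge1$, each dividing the third row with probability at least $\eta$. Put $\xi^*=\alpha_3^*+\beta_3^*-\gamma^*$ and $t=\max(\alpha_3-j^*,\beta_3-j^*,0)$. By \eqref{val},
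\begin{equation}\label{exc}
t-3\delta_p\le v_p(x_3)-\xi^*\le2t+3\delta_p .
\end{equation}
We associate to $\p$ a place and an event,
$$
\p'=(p,j^*+\lceil r/4\rceil)\in\mathcal P,\qquad\mathcal E=\{v_p(x_3)\ge\xi^*+3r/4\}.
$$
Up to a constant, $1_{\mathcal E}$ is a coordinate of $\Phi_3$. This coordinate and $\p'$ each determine $\p$ up to four choices. By Lemma~\ref{stable}(b), outside a set of places of measure $o(1)$, the covariance of $\mathcal E$ with any class of $x_1,x_2,y_1$ or $y_2$ modulo $\p'$ is $o(1)$. Outside such a set, \eqref{cov} holds at $\p'$, and $\P(\delta_p\ge r/12)=o(1)$ by \eqref{dev}. The places with $r\log p$ bounded have measure $O(1/h)$. We choose for each $n$ a place $\p$ with all these properties and with $r\log p\to\infty$.

Suppose that $\delta_p<r/12$. By \eqref{exc}, if $\p$ divides the third row then $\mathcal E$ holds. If $\mathcal E$ holds, then $\p'$ divides the third row or column, so that $\{x_1,x_2\}\equiv\{y_1,y_2\}$ modulo $\p'$. In particular $\P(\mathcal E)\ge\eta-o(1)$.

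Let $\mathcal L$ be the union of the classes modulo $\p'$ which $x_1$ takes with probability less than a fixed $\theta>0$. There are at most $1/\theta$ other classes. Hence, by \eqref{cov},
$$
\P(\mathcal E)\P(x_1\in\mathcal L)\le\sum_{l=1}^2\P(x_1\in\mathcal L,\ x_1\equiv y_l)+o(1)\le2\theta+o(1).
$$
The same holds for $x_2,y_1,y_2$. So, up to arbitrarily small probability, these variables take boundedly many classes. By the linear equation so does $x_3$.

Order the classes by decreasing probability and pass to the limit along an ultrafilter. We get five pairwise independent discrete random variables in the ultraproduct $G$ of the groups of classes, and they satisfy the linear equation. Let $Z_i$ be their images under a homomorphism $G\to\Q$, and $T(z)=\max_i\P(|Z_i|>z)$. The linear equation and independence give $T(4z)\le4T(z)^2$, so the $Z_i$ have finite variances. These add up to the variance of $Z_1+Z_2+Z_3-Z_4-Z_5=0$. So the $Z_i$ are constant for every homomorphism, and two values of the same variable differ by a torsion element of $G$.

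It follows that there is a fixed integer $m\ge1$ such that, for infinitely many $n$, each $ms_i$ lies in one class modulo $\p'$ with probability at least $9/10$. Since $r\log p\to\infty$, we have $v_p(m)<\lceil r/4\rceil$. Then $(p,j^*+1)$ is frozen, a contradiction.
\end{proof}

The difference $|\alpha_i-\alpha_i^*|$ is at most $\delta_p$ plus the number of levels above $j^*$ which divide row $i$. By Lemmas~\ref{rare} and \ref{frozen} and by \eqref{dev}, we can refine so that
$$
\sum_p|\alpha_i-\alpha_i^*|\log p\le2\varepsilon h,\qquad i=1,2,3,
$$
and likewise for the $\beta_i$. The vector $(|a_i|)$ is proportional to $(\prod_pp^{\alpha_i})$. Thus, for any two solutions, $(a_i')$ is proportional to $(r_ia_i)$ with $\hgt(r_i)\le4\varepsilon h$. We have $\sum a_i=\sum r_ia_i=0$. Unless the $r_i$ are equal, this gives
$$
[a_1:a_2:a_3]=[r_2-r_3:r_3-r_1:r_1-r_2].
$$
So either the point $[a]$ is constant on $\Sigma$, or $\hgt(a_i/a_j)\lesssim\varepsilon h$ for every solution. The same alternative holds for $[b]$. Since $h(s)\sim h$, for small $\varepsilon$ one of the two points is constant, say $[a]$.

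Fix $a$. The five variables are then the linear forms
$$
a_1b_1,\quad a_2b_2,\quad a_3b_3,\quad a_3b_3-a_1b_2,\quad a_3b_3-a_2b_1
$$
on the plane $\sum b_j=0$. No two of them are proportional, because $a_1a_2a_3\ne0$ and $a_1^2+a_1a_2+a_2^2\ne0$. So $|\Sigma|$ is at most the product of the two smallest $|A_i|$, which is at most $n^{-1/2}\Pi$. This contradicts $|\Sigma|\gtrapprox\Pi$, and Proposition~\ref{count} is proved.

\section{From counting to the quintic nonlinearity}
\begin{proof}[Proof of Theorem~\ref{th1}]
By translation we may take $k=0$, and then $\Omega=-2\tau$. Let $N_\tau=|V_\tau\cap\prod A_i|$. These numbers are bounded by distinct Fourier coefficients of $f_{A_1}f_{A_2}f_{A_3}\overline{f_{A_4}f_{A_5}}$. By \eqref{D} and the Hausdorff--Young inequality, $\|N_\tau\|_{\ell^6}\lesssim(\log 2n)^C\Pi$. We use this bound for $|\tau|>n^\delta$ and Proposition~\ref{count} for the other $\tau$. This gives
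$$
\sum_\tau\frac{N_\tau}{1+|\tau|}\lesssim n^{-\delta/7}\,\Pi .
$$
A sequence of norm one in $\ell^r$ is bounded by $\sum_{j\ge0}2^{-j/r}1_{E_j}$ with $|E_j|=2^j$. The resulting fivefold series converges as soon as $5(1/2-1/r)<\delta/7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
We may assume $r\le4$. For $u=\sum a_ke_k$ and $M=M(u)$ put
$$
\mathcal C(u)=|u|^2u-2Mu,\qquad\mathcal Q(u)=|u|^4u-6M|u|^2u+6M^2u .
$$
A space-time Fourier coefficient of $\mathcal Q(u)$ is a sum of $\chi\,a_{k_1}\overline{a_{k_2}}a_{k_3}\overline{a_{k_4}}a_{k_5}$ over the quintuples with given $k$ and $\Omega$. Here $\chi=1-\chi_1+\chi_2$, where $\chi_1$ counts the equalities $k_i=k_j$ with $i$ odd and $j$ even, and $\chi_2$ counts the pairs of disjoint equalities. If the common value in one such equality is not taken by a third input, then $\chi=0$.

By Theorem~\ref{th1}, the unpaired terms define a continuous function of $a\in\ell^r$. In a paired term we cancel the pair. The four remaining frequencies, one of which may be $k$, have the form $l$, $l+b$, $l+b+c$, $l+c$ with $2bc=\pm\Omega$. It follows that the paired terms with $\chi\ne0$ fall into $O(1+|\Omega|)$ families. In each family either all inputs are fixed, or one is fixed and the other four are $l$ plus constants. The sum over a family is continuous on $\ell^4$. The coefficients of $\mathcal C(u)$ are finite sums. All these bounds are polynomial in $\Omega$ and uniform in $k$.

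By interpolation, $\widehat{u_j}(0)\to\widehat u(0)$ in $\ell^r$. Hence $\mathcal C(u_j)\to\mathcal C(u)$ and $\mathcal Q(u_j)\to\mathcal Q(u)$ as distributions. It remains to pass to the limit in
$$
|u_j|^4u_j=\mathcal Q(u_j)+6M(u_j)\,\mathcal C(u_j)+6M(u_j)^2u_j .\qedhere
$$
\end{proof}

\begin{remark}
The proof gives no explicit value of $r$. Intervals show that $r\le5/2$ is necessary. The resonance $(N,3N,N,3N,4N)$ shows that uniform convergence of the coefficients cannot be replaced by weak convergence in Theorem~\ref{th2}. The Gaussian rule fails in degree six, since $\|n^{-1/2}f_{\{1,\dots,n\}}\|_6^6\gtrsim\log n$ \cite{Bo}.
\end{remark}

\begin{remark}\label{last}
A solution of \eqref{nls} spread over $n$ modes may leave the linear regime after a time $1/\log n$. To follow it for a fixed time, one would also like to control the interactions between groups of $n$ and $Kn$ modes, with a gain of a power of $K$, when $K$ is much smaller than any power of $n$. Theorem~\ref{th1} does not give this, and we do not know whether an analogue of Theorem~\ref{th2} holds for the nonlinear flow.
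\end{remark}

\begin{thebibliography}{99}
\bibitem{Be} J. Beck, \emph{On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H os in combinatorial geometry}, Combinatorica 3 (1983).
\bibitem{Bo} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993).
\bibitem{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).
\bibitem{CC} J. Cilleruelo, A. C\'ordoba, \emph{Trigonometric polynomials and lattice points}, Proc. Amer. Math. Soc. 115 (1992).
\bibitem{De} C. Demeter, \emph{Sharp $\Lambda(4)$ for squares}, arXiv:2612.12411.
\bibitem{DFGGL} Deng, Fan, Guo, Guo, Luo, preprint on the weak $L^6$ Strichartz estimate on the circle, as quoted in arXiv:2612.14403.
\bibitem{FLLS} R. Frank, M. Lewin, E. Lieb, R. Seiringer, \emph{Strichartz inequality for orthonormal functions}, J. Eur. Math. Soc. 16 (2014).
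\bibitem{Ga} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).
\bibitem{GMW} L. Guth, D. Maldague, H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. 26 (2024).
\bibitem{Ki} N. Kishimoto, \emph{Remark on the periodic mass critical nonlinear Schr\"odinger equation}, Proc. Amer. Math. Soc. 142 (2014).
\bibitem{Mo} L. Molinet, \emph{On ill-posedness for the one-dimensional periodic cubic Schr\"odinger equation}, Math. Res. Lett. 16 (2009).
\bibitem{OS} T. Oh, C. Sulem, \emph{On the one-dimensional cubic nonlinear Schr\"odinger equation below $L^2$}, Kyoto J. Math. 52 (2012).
\bibitem{PS} J. Pach, M. Sharir, \emph{On the number of incidences between points and curves}, Combin. Probab. Comput. 7 (1998).
\bibitem{RSZ} O. Raz, M. Sharir, F. de Zeeuw, \emph{Polynomials vanishing on Cartesian products: the Elekes--Szab\'o theorem revisited}, Duke Math. J. 165 (2016).
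\bibitem{SZ} J. Solymosi, J. Zahl, \emph{Improved Elekes--Szab\'o type estimates using proximity}, J. Combin. Theory Ser. A 201 (2024).
\bibitem{ST} E. Szemer\'edi, W. T. Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica 3 (1983).
\bibitem{XYZ} F. Xu, B. Yang, L. Zhang, \emph{Sharp Strichartz estimates and global well-posedness for the periodic quintic nonlinear Schr\"odinger equation}, arXiv:2612.46708.
\end{thebibliography}
\end{document}
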